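\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\bk}{\mathbf k}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}

\title{Topological recursion for the general quartic 2-matrix model and the general cubic 3-matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the topological expansion of the 2-matrix model whose action is a general quartic polynomial, all mixed traces included, and of the 3-matrix model with a general cubic action. The free energies are given in every genus by the topological recursion, on a spectral curve with monodromy of type $E_7$, respectively $E_6$. The proof uses the $x-y$ exchange to obtain a reduction to eigenvalues, which holds for potentials of any degree.
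\end{abstract}

\section{Introduction}

Solving a formal matrix integral usually means finding its spectral curve. The recursion of \cite{EO1} then gives every term of the expansion
\begin{equation}
\log \cZ=\sum_{g\ge0}\hbar^{2g-2}F_g(S),\qquad S=\hbar N .
\end{equation}
For two matrices this was done in \cite{CEO}, for the action $\tr(V_1(X)+V_2(Y)-XY)$. In the same model, Eynard and Orantin \cite{EOxy} computed expectation values of mixed traces, which are not functions of the eigenvalues. They used them to compare the two projections $x$ and $y$ of the spectral curve. That comparison has since become a universal formula \cite{A1,A2,A3}.

\bigskip\noindent{\bf Mixed traces in the action}

Much less is known when further mixed traces enter the action itself. Cubic 2-matrix models are solvable \cite[App.~A]{KZ}. In degree four, the solved cases include Hoppe's model \cite{Hop,KKN}, the $ABAB$ model \cite{KZJ}, the six-vertex model \cite{Kos,ZJ} and some special lines of couplings \cite{Kul}. The action
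\begin{equation}\label{KZ}
\tr\Big(\tfrac12(X^2+Y^2)+\tfrac g4(X^4+Y^4)-\tfrac h2[X,Y]^2\Big)
\end{equation}
is the standard example of a model regarded as unsolvable. It and its neighbours have been studied numerically \cite{KZ,PS}. For three matrices with a cubic action, special families have been solved as well \cite{DHK,Kul}.

We treat the general case, in all genera. A cubic action in three matrices is a symmetrized polynomial plus a multiple of $\tr Z[X,Y]$. Up to a factor, it is
\begin{equation}\label{action}
\cS=\tr\big(Z[X,Y]+\sigma\,\Phi(X,Y,Z)\big),
\end{equation}
where each monomial of $\Phi$ is averaged over its orderings. A quartic action in two matrices is $\tr(V(X,Y)-\frac h2[X,Y]^2)$ with $V$ symmetrized. Up to a factor, it results from \eqref{action} with $\Phi=z^2/2+V(x,y)$ and $h=\sigma^{-2}$, by integrating over $Z$. This family contains \eqref{KZ}, and more generally the two-state vertex models on random 4-valent maps, such as the eight-vertex model.

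The answer is as follows. Finitely many equations between critical values and periods, \eqref{mirror} below, associate to $\Phi$ a commutative polynomial $\Psi=\Phi+O(\sigma)$. The periods of the del Pezzo surfaces $\Psi=t$ define a compact curve $\Sigma$ over the $t$-sphere. Opening one cut with filling fraction $S$ gives a curve $\Sigma_S$. The recursion on $\Sigma_S$ computes every $F_g$. For $g\ge2$, its algebraic invariants are
\begin{equation}
\boxed{\ \cF_g(\Sigma_S)=F_g(S)+c_g\,S^{2-2g}+\cF_g(\Sigma)\ }
\end{equation}
with $c_g$ independent of $S$. This is Theorem \ref{thC}. It follows from an exact reduction to eigenvalues at finite $N$, Theorem \ref{thB}. A third family, of type $E_8$, is solved at the same time.

These results concern formal integrals. The curve is constructed for small $S$ and $\sigma$. Each coefficient of $F_g$ is a polynomial in the commutator coupling, so this determines $F_g$ for all values of that coupling.

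\bigskip\noindent{\bf Related work}

The three families are those for which Etingof and Ginzburg \cite{EG} showed that the equations of motion quantize a pencil of del Pezzo surfaces. This, together with the ideas of \cite{DV}, suggested our curve, although the proof does not use it. Our main outside tool is the $x-y$ exchange of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin. For $\Phi=xy+V(z)$, our reduction is close to formulas of \cite{KKN,Oko,BH}, and its case $N=1$ is related to the duality of \cite{DYZ}. Regularity at collisions of critical points, which we combine with homogeneity, is a familiar tool in Givental's theory; see \cite{Mil1,Mil2}. Recursions with Weyl group monodromy appear in \cite{BE,Bri}. Section 4 adapts the methods of \cite{BEO,Bor}.

\section{Reduction of mixed traces to eigenvalues}

In this section $\Phi$ has any degree and $\sigma$ is a formal variable. The coefficients of $\Phi$ lie in $\FF[[\sigma]]$, where $\FF\supset\C$ is an algebraically closed field. We assume that $\Phi_0=\Phi|_{\sigma=0}$ is Morse, that is, its critical points $p_1,\dots,p_\mu$ are nondegenerate.

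Put $(X,Y,Z)=p_i+\sigma J$. To leading order, the equations of motion say that $J$ is a representation of a Lie algebra isomorphic to $\mathfrak{sl}_2$. Let $J^{(m)}$ be the irreducible one of dimension $m$. Every list $\lambda=(i_a,m_a)_{a=1,\dots,\ell}$ gives a saddle point
\begin{equation}
M_\lambda=\bigoplus_a\big(p_{i_a}+\sigma J^{(m_a)}+O(\sigma^2)\big),\qquad N=\sum_a m_a .
\end{equation}
It is nondegenerate transversally to its $GL_N$-orbit. For blocks at the same point, this is the vanishing of $H^1(\mathfrak{sl}_2,\cdot)$. For blocks at different points it already holds for $\tr Z[X,Y]$. We write $\cS_{i,m}$ for the value of $\cS$ on the block $(i,m)$.

Let $\cZ_\lambda$ be the stationary phase expansion of $\int e^{-\cS/\hbar}dX\,dY\,dZ$ at this orbit, the volume of the orbit being omitted. All integrals of this kind are formal Gaussian integrals. They obey the change of variables formula, Fubini's theorem, and $\int e^{-yc/\hbar}f(c)\,dy\,dc\simeq f(0)$. Here $\simeq$ means equality up to a nonzero complex constant and a power of $\hbar$.

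\subsection{Loop equations}

A {\bf system} consists of even series $T_i(k)\in\FF[[k,\sigma]]$ with $T_i''(0)$ invertible, and of symmetric forms $\om_{g,n}=\big(\om_{g,n}^{i_1\dots i_n}(k_1,\dots,k_n)\big)$ which change sign under each $k_j\to-k_j$. We require
\begin{equation}
\om^i_{0,1}=k\,dT_i,\qquad \om_{0,2}^{ij}=\delta_{ij}B_0+\text{regular},\qquad
B_0=\frac{2\,dk\,dk'}{(k-k')^2}+\frac{2\,dk\,dk'}{(k+k')^2}.
\end{equation}
Apart from $B_0$, each form is a power series in the $k_j$ and $\sigma$, divided by a monomial. Let $U_{g,n}$ be the primitive of $\om_{g,n}$ which is odd in every variable, with $B_0$ omitted for $(0,2)$.

We also require the values $U_{0,2}(m\sigma,m'\sigma)$ to be {\it small}. This means that they lie in $\FF[[\sigma]]$ and that their constant term is zero or, in setting (II) below, of positive valuation. The exponential of a small element is defined, and it lies in $\C$ only if the element is zero.

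To a system we attach the eigenvalue integrals
\begin{multline}\label{gas}
C_\lambda[\om]=\int\prod_a\frac{dk_a}{k_a}\,e^{-m_a\sigma T_{i_a}(k_a)/\hbar}
\prod_{a<b,\ i_a=i_b}\Big(\frac{k_a-k_b}{k_a+k_b}\Big)^2\\
\times\exp\sum_{g\ge0,\,n\ge1}\frac{\hbar^{2g-2+n}}{n!}\sum_{a_1,\dots,a_n}U_{g,n}^{i_{a_1}\dots i_{a_n}}(k_{a_1},\dots,k_{a_n}),
\end{multline}
expanded at the saddle point $k_a=m_a\sigma$. The {\bf loop equations} are
\begin{equation}\label{loop}
\om^{ii}_{g-1,n+2}(k,k,I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\om^i_{g_1,|I_1|+1}(k,I_1)\,\om^i_{g_2,|I_2|+1}(k,I_2)=O(k^2)\,dk^2 .
\end{equation}
Here $I$ stands for $n$ further points. The term $\om_{0,2}^{ii}(k,k)$ is taken after subtracting $2\,dt\,dt'/(t-t')^2$, where $t=T_i(k)$.

Let $\gamma_i$ be the vanishing cycle of $p_i$ in the surface $\Phi_0=t$, and put
\begin{equation}\label{period}
k_f^i(t)=\frac1{2\pi i}\int_{\gamma_i}\frac{f\,dx\,dy\,dz}{d\Phi_0}.
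\end{equation}
Its expansion at $t=\Phi_0(p_i)$ is an algebraic expression in the Taylor coefficients at $p_i$, and is invariant under formal changes of coordinates.

\begin{theorem}\label{thA}
There is a unique system $\om$ such that $\cZ_\lambda\simeq C_\lambda[\om]$ for all $\lambda$. It satisfies the loop equations. At $\sigma=0$, $T_i$ is the inverse function of the period $k=k^i_1(t)$.
\end{theorem}

In particular, comparing the exponents gives
\begin{equation}\label{crit}
\cS_{i,m}=\int_0^{m\sigma}T_i(k)\,dk .
\end{equation}
Uniqueness is Lemma \ref{unique} in Appendix B. We prove existence in three steps.

\subsection{Normal form}

We need the construction in two settings.
\begin{itemize}
\item[(I)] $R=\FF$ and $\eps=0$. Each $p_i$ forms a cluster by itself.
\item[(II)] $R=\mathbb K[[\eps]]$ with $\mathbb K\supset\C$ algebraically closed, $\FF$ is the field of Puiseux series over $\mathbb K$, and $\Phi$ has coefficients in $R[[\sigma]]$. Each $p_i$ has a limit at $\eps=0$. It is an isolated critical point of $\Phi_0|_{\eps=0}$, with Hessian of rank at least 2. Points with the same limit form a cluster.
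\end{itemize}
Setting (I) proves the theorem, and (II) will control collisions of critical points. Let $q_c$ be the limit point of the cluster $c$. A power series over $R$ centred at $q_c$ can be re-expanded at each $p_i$ of the cluster, and hence at $M_\lambda$.

Put $\cS_1=\tr(Z[X,Y]+\sigma XY)$.

\begin{proposition}\label{normal}
With one triple of matrices $M_c=(X_c,Y_c,Z_c)$ for each cluster,
\[
\cZ_\lambda\simeq\int\prod_c dM_c\,e^{-\cS_1(M_c)/\hbar}\ \exp\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\sum_{u_1,\dots,u_n}V_{g,n}(u_1,\dots,u_n),
\]
where the $u_j$ run over the eigenvalues of the $Z_c$. For each choice of clusters, $V_{g,n}\in R[[u_1,\dots,u_n,\sigma]][1/\sigma]$, and it does not depend on $\lambda$. The series $V_{0,2}$ has no pole in $\sigma$ and vanishes at $u_j=\eps=\sigma=0$. Finally $V_{0,1}=-\sigma t_0(u)+O(\sigma^2)$, where $\Phi_0=xy+t_0(z)$ in some volume preserving formal coordinates over $R$ at $q_c$.
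\end{proposition}

\begin{proof}
Call an exponent {\it graded} if it is a sum of terms $\hbar^{2g-2+n}\times$(a product of $n$ traces), with $g\ge0$ and $n\ge1$. We count $\tr1$ as a trace.

{\it Separation of the clusters.} Affine substitutions of determinant 1 preserve $\tr Z[X,Y]$, so we may assume that $x$ separates the $q_c$. Conjugate $X$ to block diagonal form, with one block for each cluster. Then integrate over the off-diagonal blocks of $Y$ and $Z$. Their quadratic form is a perturbation of $\sum(x(q_c)-x(q_{c'}))\tr Y_{cc'}Z_{c'c}$, which is nondegenerate.

Each vertex has at least two off-diagonal legs, so there are no tree diagrams. A connected ribbon graph of genus $g$ with $n$ faces gives $\hbar^{2g-2+n}$ times $n$ traces of diagonal blocks. At $\sigma=0$, the one-loop determinant cancels the Jacobian of the block diagonalization. The exponent is now graded. Its $(0,1)$ term is $-\sum_c\cS(M_c)/\hbar$ and its $(0,2)$ term is $O(\sigma)$.

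{\it The classical action.} In one cluster, take affine coordinates of determinant 1, centred at $q_c$, in which the quadratic part of $\Phi_0|_{\eps=0}$ is $xy$ plus a multiple of $z^2$. Give degree 2 to $X,Y$ and degree 3 to $Z,\sigma,\eps$. Then $\cS_1$ has degree 7, and all other nonconstant terms of $\cS$ have higher degree.

Let $\xi$ run over the derivations of the free algebra. Modulo the expressions $\xi\cS_1$, we may use under the trace the relations
\[
[X,Y]=0,\qquad [X,Z]=\sigma X,\qquad [Z,Y]=\sigma Y .
\]
They preserve the numbers of $X$'s and $Y$'s. From $\tr[Z,X^aY^bZ^r]=0$ we get $\sigma\tr X^aY^bZ^r\equiv0$ for $a\ne b$. From $\tr[X,X^{a-1}Y^aZ^{r+1}]=0$ we get the same for $a=b\ge1$, by induction on $r$. Hence $\sigma\tr w\equiv0$ for every word $w$ containing $X$ or $Y$, and reordering a word does not change the class of its trace. We conclude:
\begin{itemize}
\item[$(*)$] if a series $w$ becomes divisible by $\sigma$ when its letters are made to commute, then $\tr w=\tr w(0,0,Z)+\xi\cS_1$ for some $\xi$. If $w$ is homogeneous, $\xi$ can be taken homogeneous.
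\end{itemize}

The action has this divisibility property, and substitutions preserve it. Suppose that $\cS=\cS_1+\tr V(Z)+\tr w$, where $w$ is made of words containing $X$ or $Y$ and starts in degree $e>7$. Write its lowest part as $\xi\cS_1$. The substitution $M\to M-\xi M$ then raises $e$. These substitutions converge, and bring the action to the form $\cS'=\cS_1+\tr V(Z)$, with $V$ divisible by $\sigma$. The logarithm of their Jacobian is a double trace of positive degree.

On $1\times1$ matrices this gives $\Phi_0=xy+t_0(z)$. At $\sigma=0$ the substitution preserves $\tr Z[X,Y]$. Expanding this identity to third order around a scalar triple shows that the commutative Jacobian is 1.

{\it The other terms.} Iterating $(*)$ for $\sigma w$ gives, for any $w$,
\[
\tr w=\tr v(Z)+\sigma^{-1}\xi\cS',
\]
where $v$ has no pole in $\sigma$ and starts in no lower degree than $w$. Take a term $\hbar^p\tr w_1\cdots\tr w_n$ with $p=2g-2+n\ge0$, and write $\tr w_1$ in this way. Change variables by the time one flow of
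\[
\hbar^{p+1}\sigma^{-1}\,\tr w_2\cdots\tr w_n\ \xi .
\]
At order $\hbar^p$ this replaces $\tr w_1$ by $\tr v(Z)$. All other changes are of higher order in $\hbar$. The exponent stays graded. Indeed, the vector field takes a term of type $(g',n')$ to type $(g+g',n+n'-1)$, and its divergence has types $(g,n+1)$ and $(g+1,n-1)$. We treat all the factors in turn, and proceed by induction on $p$.
\end{proof}

\subsection{Integration over the angles}

Take one formal disc with coordinate $u$ for each cluster. Put $\nabla f(u)=f(u+\sigma/2)-f(u-\sigma/2)$. This is $\sigma\partial_u$ times an invertible operator, so we can write
\[
V_{g,n}=\nabla_1\cdots\nabla_n\,\varphi_{g,n},\qquad t(u)=-\varphi_{0,1}'(u)=t_0(u)+O(\sigma).
\]
For points $u_j$ with charges $e_j=\pm1$, of total charge zero in each disc, define
\begin{equation}\label{K}
K(u)=\prod_{j<l}(u_j-u_l)^{e_je_l}\,\exp\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\sum_{j_1,\dots,j_n}e_{j_1}\cdots e_{j_n}\,\varphi_{g,n}(u_{j_1},\dots,u_{j_n}).
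\end{equation}
The product runs over pairs in the same disc.

\begin{lemma}\label{strings}
$\cZ_\lambda\simeq\int K\prod_a dv_a$, with charges $\pm1$ placed at $u_a^\pm=v_a\pm m_a\sigma/2$.
\end{lemma}

\begin{proof}
Work in one cluster, with $\mathfrak g=\mathfrak{gl}_N$. Integration over $Y$ imposes $[Z,X]+\sigma X=0$. At the saddle point, $X$ is a nilpotent $e$ with Jordan blocks of sizes $m_a$. Complete it to an $\mathfrak{sl}_2$-triple $(e,h,f)$. Write its centralizer as $\mathfrak l\oplus\mathfrak n$, where $\mathfrak l$ centralizes the triple and $\mathfrak n$ has positive $h$-weights.

The constraint holds for $X=e$ and $Z\in-\sigma h/2+\mathfrak l+\mathfrak n$, and for the conjugates of such pairs. Transversally to this family, the variations of $Z$ produce $[e,\mathfrak g]$. So the Jacobian of the constraint is a constant times $\det(\ad Z+\sigma)$ on $\mathfrak g/[e,\mathfrak g]$. Next conjugate away the $\mathfrak n$-component of $Z$, which gives the Jacobian $\det(\ad Z)$ on $\mathfrak n$. Finally diagonalize the $\mathfrak l$-component by Weyl's formula, and call its eigenvalues $v_a$.

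The block $(a,b)$ of $\mathfrak g$ contains each spin $j=|m_a-m_b|/2,\dots,(m_a+m_b)/2-1$ once. With $v_{ab}=v_a-v_b$, the three factors together are
\[
{\prod_{a,b,j}}'\ \frac{v_{ab}-\sigma j}{v_{ab}+\sigma(j+1)}\ \simeq\
\prod_a\frac1{m_a\sigma}\prod_{a<b}\frac{v_{ab}^2-\sigma^2(m_a-m_b)^2/4}{v_{ab}^2-\sigma^2(m_a+m_b)^2/4}.
\]
The prime omits the numerators with $a=b$ and $j=0$. At the saddle point $t(u_a^+)=t(u_a^-)$. Thus $v_{ab}$ is $O(\sigma^2)$ if $i_a=i_b$, and is invertible otherwise. The two determinants are therefore nonzero, which justifies these steps.

The last product is the prefactor of \eqref{K}. The eigenvalues of $Z$ form strings of step $\sigma$ centred at the $v_a$, so the sums of the $V_{g,n}$ telescope to the exponent of \eqref{K}.
\end{proof}

\subsection{The $x-y$ exchange}

We now exchange $u$ and $t$. Put $\eta_{g,n}=d_1\cdots d_n\varphi_{g,n}$, and add $du\,du'/(u-u')^2$ to $\eta_{0,2}$ when both points are in the same disc. We quote the following result. It assumes neither a recursion nor integrability for the $\eta_{g,n}$.

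\begin{proposition}[\cite{A1,A2,A3}]\label{swap}
There are symmetric forms $\hat\eta_{g,n}$, with $\hat\eta_{0,1}=u\,dt$ and $\hat\eta_{0,2}=\eta_{0,2}$, which have the following properties.
\begin{itemize}
\item[(a)] For $2g-2+n>0$, the coefficient of $\hat\eta_{g,n}$ is a universal polynomial in the derivatives of the $\varphi$'s, the $1/t'(u_j)$ and the $1/(u_j-u_l)$. It has no pole on the diagonals.
\item[(b)] Let $u\mapsto\bar u$ be the local involution at a simple zero of $dt$. There, $\hat\eta_{g,n+1}(u,I)+\hat\eta_{g,n+1}(\bar u,I)$ is regular (the linear loop equation), and $\hat\eta_{g-1,n+2}(u,\bar u,I)+\sum\hat\eta_{g_1,|I_1|+1}(u,I_1)\,\hat\eta_{g_2,|I_2|+1}(\bar u,I_2)$ has a double zero.
\item[(c)] Let $\hat K$ be the expression \eqref{K} built from $\hat\eta$, divided by $\prod_j\sqrt{t'(u_j)}$ and regarded as a function of the $t_j=t(u_j)$. Then
\[
K(u)\simeq\int\prod_j dt_j\ e^{-\sum_j e_jt_ju_j/\hbar}\,\hat K .
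\]
\end{itemize}
\end{proposition}

Up to the usual signs, $\hat\eta$ is the $x-y$ dual of $\eta$. Part (a) is the formula of \cite{A1} together with Proposition 4.6 there. Part (b) holds because $\eta$ is regular at the zeros of $dt$; see \cite[\S5]{A1} and \cite[\S4]{A3}. Part (c) is \cite[Theorem 4.3]{A2}. For polynomial $\varphi$'s these are, at each order in $\hbar$, identities between rational functions. So they hold over any field of characteristic zero. By continuity they hold for our formal series, and also when points of equal charge coincide.

\begin{proof}[Proof of existence in Theorem \ref{thA}]
The zeros of $dt$ are simple and correspond to the $p_i$. Near each of them take the coordinate $k=u-\bar u$, and write $t=T_i(k)$. By the {\it odd part} of a form $\eta$ we mean the collection of the $\eta(u)-\eta(\bar u)$ at these points. Let $\om_{g,n}$ be the odd part of $\hat\eta_{g,n}$ in every variable. The identity $(\eta-\bar\eta)^2=(\eta+\bar\eta)^2-4\eta\bar\eta$ turns (b) into \eqref{loop}.

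Insert (c) into Lemma \ref{strings}. Integration over $v_a$ imposes $t_a^+=t_a^-$, so that
\[
\cZ_\lambda\simeq\int\prod_a dt_a\,e^{-m_a\sigma t_a/\hbar}\,\hat K,
\]
with charges $\pm1$ at the conjugate points $\pm k_a$. The half-form $\hat K\prod\sqrt{dt_j}$ does not depend on the local coordinates used in \eqref{K}: a change of the prefactor is compensated by the change of the double pole subtracted from $\eta_{0,2}$. In the coordinates $k$, the integral is \eqref{gas}. The values of $U_{0,2}$ are small because those of $V_{0,2}$ are.

It remains to identify $T_i$ at $\sigma=0$. When $\Phi_0=xy+t_0(z)$, the cycle $\gamma_i$ is swept out by circles in $x$ over the segment from $\bar u$ to $u$. Let $f^\natural(z,xy)$ be the sum of the monomials of $f$ with equal degrees in $x$ and $y$. Then
\begin{equation}\label{kf}
k^i_f(t)=\int_{\bar u}^{u}f^\natural\big(v,\,t-t_0(v)\big)\,dv .
\end{equation}
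In particular $k_1^i=u-\bar u$.
\end{proof}

\subsection{Example, first terms}

Take $\Phi=xy+cz^2$. Then $T=c\,(k^2/4-\sigma^2/12)$ and $\om_{0,2}=B_0$, which is the Airy curve. The next terms are
\[
U_{1,1}=\frac1{3ck^3},\qquad U_{0,3}=\frac{32}{c\,k_1k_2k_3}.
\]
For $N=1$ the matrix integral is Gaussian, so the term of order $\hbar$ in \eqref{gas} must vanish. In units of $\hbar/(c\sigma^3)$, the $U$'s contribute $\frac13+\frac{16}3$. The Laplace expansion of $\int k^{-1}e^{c(k^3/6-\sigma k^2/4)/\hbar}dk$ contributes $-2-2-\frac53$. The sum is zero.

\subsection{Conclusion of section 2}

For a potential of any degree, the model reduces to eigenvalues, with an interaction that obeys the loop equations. These equations give the poles of $\om_{g,n}$ in terms of lower forms. They leave the regular parts undetermined, as in the blobbed recursion of \cite{BS}. We now determine the regular parts for three families of potentials.

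\section{Proof of the topological recursion for the cubic and quartic models}

Give $x,y,z$ the weights $(1,1,1)$, $(1,1,2)$ or $(1,2,3)$, and let $d=3,4,6$ be their sum. The first case is the cubic 3-matrix model, and the second contains the quartic 2-matrix model.

Let $\Psi$ be a Morse polynomial of weight at most $d$, whose part $\Psi_d$ of weight $d$ has an isolated critical point. It has $\mu=8,9,10$ critical points $p_i$. Its critical values $a_i$ need not be distinct. Fix a monomial basis $f_1=1,\dots,f_\mu$ of the Jacobi ring of $\Psi_d$. The weights $d_a$ of the $f_a$ are less than $d$, except $d_\mu=d$.

Minus the intersection form on $H=H_2(\{\Psi=t\},\C)$ has a radical of rank 2. The quotient $\hh$ is the reflection representation of type $E_{\mu-2}$, and the vanishing cycles $\gamma_i$ are roots. We identify $\hh$ with the annihilator of the radical in $H^*$. The {\bf spectral curve} $\Sigma$ is the finite Galois cover of the $t$-sphere on which the local system $\hh$ becomes trivial.

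A {\it form} on $\Sigma$ will mean an $\hh$-valued 1-form $\eta$ which is equivariant under the Galois group. We write $\eta^\gamma$ for its value on a cycle $\gamma$, and $\eta^i$ for $\eta^{\gamma_i}$ near $a_i$. The periods \eqref{period} of $\Psi$ over all cycles form a vector $\bk_f(t)\in H^*$. We put $\bk=\bk_1$. Near $a_i$ we use the coordinate $k=\bk^i$, and write $t=T_i^\Psi(k)$.

Let $B$ be the normalized Bergman kernel of $\Sigma$, described in Appendix A. Starting from $\om^\Psi_{0,1}=\bk\,dt$ and $\om^\Psi_{0,2}=B$, define
\begin{equation}\label{TR}
\om^\Psi_{g,n+1}(z,I)=-\frac18\sum_i\Res_{k=0}\frac{\int_0^kB(z,\cdot)^i}{k\,dT^\Psi_i}\ Q^i_{g,n}(k,I).
\end{equation}
Here $Q^i_{g,n}$ is the left side of \eqref{loop} for $\om^\Psi$, without the two terms containing $\om_{0,1}$. This is the recursion of \cite{EO1}, written for odd parts, on the local curve with $x=T_i^\Psi(k)$, $y=k/2$ and kernel $\delta_{ij}\,dk\,dk'/(k-k')^2+\frac14(B^{ij}-\delta_{ij}B_0)$. So $\om^\Psi$ is symmetric and satisfies \eqref{loop} \cite{EO1,BEO}.

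\begin{theorem}\label{thB}
There is a unique polynomial $\Phi=(1+c_0)\Psi+\sum_ac_af_a$, with $c_0,\dots,c_\mu$ analytic in $\sigma$ and vanishing at $\sigma=0$, whose critical values satisfy
\begin{equation}\label{mirror}
\cS_{i,1}=\int_0^\sigma T_i^\Psi\,dk\quad(i=1,\dots,\mu),\qquad \cS_{1,2}=\int_0^{2\sigma}T^\Psi_1\,dk .
\end{equation}
For this $\Phi$ there is a series $\kappa\in\sigma\C[[\sigma]]$ such that, for all $\lambda$,
\begin{equation}\label{main}
\boxed{\ \cZ_\lambda\simeq e^{\kappa N^2}\,C_\lambda[\om^\Psi]\ }
\end{equation}
\end{theorem}

The map $\Psi\mapsto\Phi$ is analytic, and is the identity at $\sigma=0$. So every Morse $\Phi$ of weight at most $d$, with $\Phi_d$ as above, is obtained for small $\sigma$.

\subsection{Preliminaries}

We first choose a formal $\Phi$ for which $\om_{0,1}=\om_{0,1}^\Psi$. We then identify $\om_{0,2}$, and finally the other $\om_{g,n}$. Each time, we show that the discrepancy stays finite when critical points collide, and then we count weights.

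Let $\cP$ be the set of polynomials of weight at most $d$ whose leading part has an isolated critical point with Jacobi basis $(f_a)$. It is the product of an open set of leading parts with a vector space of lower terms. The coefficient of a monomial of weight $e$ has weight $d-e$. Therefore {\it a regular function on $\cP$ of negative weight is zero}.

Let $\Psi$ be the generic point of $\cP$, and let $\FF$ be the algebraic closure of $\C(\cP)$. Put $D\eta=d(\eta/dt)$. This operator is invertible on odd Laurent series in $k$, and it raises the pole order by 2. We have $d\bk_f^i=(f(p_i)+O(k^2))\,dk$, and the matrix $f_a(p_i)$ is invertible. So every collection of odd forms has a unique expansion
\begin{equation}\label{basis}
(\eta^i)_i=\sum_{a,r}c_{a,r}\,D^r d\bk_{f_a},\qquad r\in\mathbb Z\ \text{bounded above}.
\end{equation}
It is regular in $k$ exactly when only $r\le0$ occurs. We call the $c_{a,r}$ its {\it coordinates}. We use the same word for several variables, and for each power of $\sigma$. The form $D^rd\bk_{f_a}$ has weight $d_a-rd$.

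We consider potentials $\Phi=(1+c_0)\Psi+\sum c_af_a$ with $c_0,c_a\in\sigma\,\mathcal O(\cP)[[\sigma]]$, of weights $0$ and $d-d_a$. Let $\om$ be the system of Theorem \ref{thA}. Its uniqueness has two consequences.
\begin{itemize}
\item The Galois group permutes its components as it permutes the $p_i$. So its coordinates are rational functions on $\cP$.
\item Since $\tr Z[X,Y]$ has weight $d$, rescaling the matrices amounts to rescaling $\Psi$ and $\hbar$, with $\hbar$ of weight $d$. So $\om_{g,n}$ has weight $(2-2g-n)d$.
\end{itemize}

\subsection{Regularity at collisions of critical points}

Fix an irreducible divisor of $\cP$. Complete the local ring at its generic point and extend the residue field, to get $R=\mathbb K[[\eps]]$. The Jacobi ring of $\Psi$ over $R$ is free with basis $(f_a)$, so the $p_i$ have limits. The 2-jet at a given point of a polynomial of weight at most $d$ is arbitrary. Hence polynomials having a critical point of corank at least 2 form a set of codimension at least 3.

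We are therefore in setting (II). By Lemma \ref{unique}, the construction in that setting gives the same system $\om$. To prove that a coordinate is regular on $\cP$, it suffices to show that it lies in $R$, for every divisor.

\begin{lemma}\label{tame}
Let $\eta\in\bigoplus_cR[[u]][1/t_0']\,du$ satisfy the linear loop equation at every zero of $t_0'$. Then the coordinates of its odd part lie in $R$. The same holds in several variables.
\end{lemma}

\begin{proof}
Suppose first that $\eta$ has no poles. By \eqref{kf}, $d\bk_f$ is the odd part of
\[
\eta_f=d\int_0^uf^\natural\big(v,t_0(u)-t_0(v)\big)\,dv\ \equiv\ f(0,0,u)\,du\pmod{t_0'} .
\]
The $f_a$ span the Jacobi ring $\bigoplus_cR[[u]]/(t_0')$. So $\eta=\sum c_a\eta_{f_a}+G\,dt_0$, with $c_a\in R$ and $G$ a power series over $R$. The odd part of $G\,dt_0$ is $D^{-1}$ of the odd part of $dG$, and we iterate.

Now let $\eta$ have denominator $(t_0')^r$ with $r\ge1$. Its residues vanish by the linear loop equation. After inverting $\eps$, the zeros of $t_0'$ are simple. Integration by parts then gives $\eta=dG$, with $G\in\eps^{-s}(t_0')^{1-r}R[[u]]$ on each disc. If $s>0$, the reduction of $\eps^sG$ modulo $\eps$ has zero derivative, so it is a constant. Subtracting a constant from $G$ lowers $s$, and we may take $s=0$. Then $\eta=D(G\,dt_0)$. The form $G\,dt_0$ satisfies the hypothesis with a smaller $r$, and we conclude by induction.

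In several variables, clear the denominators in all variables but one, expand in those variables, and take coordinates in the remaining one. The hypothesis persists in the other variables, so we can repeat.
\end{proof}

\begin{lemma}\label{repar}
Let $1\le j\le\infty$. If $T_i(0)\equiv a_i\pmod{\sigma^j}$ for all $i$, then $t\equiv t_0\pmod{\sigma^j}$ after a change of coordinate $u\to u+O(\sigma)$ defined over $R$.
\end{lemma}

\begin{proof}
Suppose that $t=t_0+\sigma^r\delta+\dots$ with $r<j$. The critical values agree at this order, so $\delta$ vanishes at the zeros of $t_0'$. By Weierstrass division, $\delta/t_0'\in R[[u]]$. The change $u\to u-\sigma^r\delta/t_0'$ removes $\delta$.
\end{proof}

\subsection{Identification of the system}

\begin{proposition}\label{p01}
One can choose $\Phi$ so that $T_i=T_i^\Psi$ for all $i$.
\end{proposition}

\begin{proof}
This holds at $\sigma=0$. Suppose that $T_i=T_i^\Psi+\sigma^j\delta T_i+\dots$. The function $\int_0^kT_i$ is the critical value of $\int_{v-k/2}^{v+k/2}t(u)\,du$ with respect to $v$. Differentiating in $\sigma$ and $k$ shows that $\partial_\sigma T_i\,dk$ is the odd part of the regular form $\partial_\sigma t\,du$. Write this form in the coordinate of Lemma \ref{repar}, and take the coefficient of $\sigma^{j-1}$. Lemma \ref{tame} shows that the coordinates of $\delta T\,dk$ are regular on $\cP$.

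The coordinate $c_{a,r}$ has weight $d-d_a+rd$, and $r\le0$. So $\delta T\,dk$ is a combination of the $d\bk_{f_a}$ and of $D^{-1}d\bk=\bk\,dt$.

We now correct $\Phi$. By \eqref{crit} and interpolation in $m$, the coefficients of $T_i$ are finite linear combinations of those of the $\cS_{i,m}$. They therefore depend analytically on $\Phi$, compatibly with substitution of a series $\Phi(\sigma)$. Under $\Psi\to\Psi+sf$, the period varies by $-s\,\partial_t\bk_f$. Hence adding $\sigma^jf$ to $\Phi$ adds $d\bk_f$ to $\delta T\,dk$.

It remains to produce $\bk\,dt$. Division by the Jacobian ideal gives $\Psi=\xi\Psi+\sum b_af_a$, where $\xi$ is the Euler field divided by $d$, plus a field of negative weight. Thus $\operatorname{div}\xi=1$. By Stokes' formula $\partial_t\bk_{\xi\Psi}=\bk_{\operatorname{div}\xi}$, so that
\begin{equation}\label{euler}
d\bk_\Psi=\bk\,dt+\sum_ab_a\,d\bk_{f_a}.
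\end{equation}
A correction in the span of $\Psi$ and the $f_a$, with regular coefficients of the required weights, therefore removes $\delta T$.
\end{proof}

From now on $\Phi$ is so chosen. We use the coordinate of Lemma \ref{repar} with $j=\infty$, in which $t=t_0$.

\begin{proposition}\label{p02}
$\om_{0,2}=B+b\,d\bk\otimes d\bk$, with $b$ of weight zero and $\sigma^2b\in\sigma\,\mathcal O(\cP)[[\sigma]]$.
\end{proposition}

\begin{proof}
The difference $\delta=\om_{0,2}-B$ is regular in $k,k'$. Write $\delta_{r,r'}$ for its coordinates, omitting the indices $a$. They vanish unless $r,r'\le0$.

The form $(D_1+D_2)\eta_{0,2}$ has no pole on the diagonal, because
\[
(D_1+D_2)\frac{du\,du'}{(u-u')^2}=d_1d_2\,\frac{1/t_0'(u)-1/t_0'(u')}{u-u'} .
\]
It satisfies the linear loop equation, which $D$ preserves. So the coordinates of $(D_1+D_2)\om_{0,2}$ lie in $R$. By Lemma \ref{curve}, $(D_1+D_2)B$ involves only $r,r'\ge1$. Hence $\delta_{r-1,r'}+\delta_{r,r'-1}\in R$ whenever $r'\le0$. Descending from $r=1$, we find that all $\delta_{r,r'}$ lie in $R$. Since $\delta$ has weight zero, only its $d\bk\otimes d\bk$ term survives. The last assertion follows from the smallness of $U_{0,2}$.
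\end{proof}

Put $\kappa=\sigma^2b/2$. In Lemma \ref{strings} we have $\sum e_ju_j=N\sigma$. So multiplying $\cZ_\lambda$ by $e^{-\kappa N^2}$ amounts to subtracting $b\,uu'$ from $\varphi_{0,2}$, in the original coordinate. Everything above applies to these modified integrals. We again call their system $\om$. It has $\om_{0,1}=\om^\Psi_{0,1}$ and $\om_{0,2}=B$.

\begin{proposition}\label{pgn}
$\om_{g,n}=\om^\Psi_{g,n}$ for all $g,n$.
\end{proposition}

\begin{proof}
Use induction on $2g-2+n>0$. Both systems satisfy \eqref{loop}, so $\delta=\om_{g,n}-\om^\Psi_{g,n}$ has no pole in its first variable. By symmetry it has no pole at all. Thus $\delta$ involves only indices $r_j\le0$. By \eqref{TR} and Lemma \ref{curve}, $\om_{g,n}^\Psi$ involves only indices $r_j\ge1$.

The nonzero coordinates of $\delta$ are therefore coordinates of $\om_{g,n}$. By Proposition \ref{swap}(a),(b) and Lemma \ref{tame}, they are regular on $\cP$. Their weights are
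\[
(2-2g-n)\,d-\sum_j(d_{a_j}-r_jd)<0 ,
\]
so they vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
We have proved \eqref{main} for generic $\Psi$. The coefficients of both sides are continuous on the Morse locus, so it holds for every Morse $\Psi$. By \eqref{crit}, our formal $\Phi$ satisfies \eqref{mirror}.

Write \eqref{mirror} as equations for $\cS_{i,1}/\sigma$ and $(\cS_{1,2}-2\cS_{1,1})/\sigma^3$. They are analytic in $(c,\sigma)$, and at $\sigma=0$ they prescribe the $T_i(0)$ and $T_1''(0)$. Their linearization in $c$ is read from $\delta T\,dk=c_0\,d\bk_\Psi+\sum c_a\,d\bk_{f_a}$. If all $\delta T_i(0)$ vanish, then \eqref{euler} gives $\delta T\,dk=c_0\,\bk\,dt$, so $\delta T_1''(0)=2c_0T_1''(0)$. The linearization is thus invertible. By the implicit function theorem, \eqref{mirror} has a unique formal solution, and this solution converges.
\end{proof}

\section{The free energies $F_g$}

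Fix $\Psi$ and a small $\sigma\ne0$, and let $\Phi$ be as in Theorem \ref{thB}. The usual formal matrix integral is the expansion at a scalar saddle point. So take for $\lambda$ the list of $N$ copies of $(1,1)$. Then
\begin{equation}
\log\frac{\cZ_\lambda}{\text{leading term}}=\sum_g\hbar^{2g-2}F_g(S),\qquad F_g(S)=\sum_{n\ge1,\ 2g-2+n>0}F_{g,n}\,S^n,
\end{equation}
where $F_{g,n}$ is the sum over connected ribbon graphs of genus $g$ with $n$ faces. For this $\lambda$, the normalized coefficients of both sides of \eqref{main} are holomorphic in a fixed punctured disc in $\sigma$. So we may compute $F_g$ from $C_\lambda[\om^\Psi]$. We now write $\om$ for $\om^\Psi$.

\subsection{Definition of the curve with a cut}

Put $t_*=T_1^\Psi(\sigma)$, and let $\gamma_*$ be $\gamma_1$ continued to $t_*$. For $s\in\{1,\dots,\mu,*\}$, let $\Gamma_s$ be a small circle around $a_s$ or $t_*$. Put
\[
Y_i=\bk^{\gamma_i}\,dt,\qquad Y_*=(\bk^{\gamma_*}-\sigma)\,dt .
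\]
Inside $\Gamma_*$, the $\gamma_*$-component of a $(0,1)$ form will always include the term $-\sigma\,dt$. We represent the period $\cA$ of Appendix A by cycles that avoid the circles, and also avoid a disc containing $\Gamma_1$ and $\Gamma_*$.

An {\it outer form} is a form holomorphic outside the circles, with $\cA=0$, whose components orthogonal to the $\gamma_s$ attached to a circle extend holomorphically inside that circle. Its {\it charge} is $\frac1{4\pi i}\oint_{\Gamma_*}\eta^{\gamma_*}$. By Cauchy's formula,
\begin{equation}\label{cauchy}
\eta(z)=\sum_s\frac1{4\pi i}\oint_{\Gamma_s}\Big(\int B(z,\cdot)^{\gamma_s}\Big)\,\eta^{\gamma_s},
\end{equation}
where the primitives are odd in $k$. So an outer form is determined by the polar parts of the Laurent series of the $\eta^{\gamma_s}$ on the circles.

\begin{theorem}\label{thC}
For small $S\neq0$ there is a unique small outer form $\eta_S$ of charge $S$ such that each $(Y_s+\eta_S^{\gamma_s})^2/dt^2$ extends holomorphically inside $\Gamma_s$. It continues analytically to a compact curve $\Sigma_S$. The finite branch points of $\Sigma_S$ are $\mu$ points $a_i(S)$, with monodromy the reflections in the $\gamma_i$, and two points near $t_*$, with monodromy the reflection in $\gamma_*$.

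Let $W_{g,n}$ be given by the recursion \eqref{TR} on $\Sigma_S$, starting from $W_{0,1}=\bk\,dt+\eta_S$ and the Bergman kernel normalized on $\cA$ and $\Gamma_*$. Then, for every $g\ge0$,
\begin{equation}\label{Fg}
(2-2g-S\partial_S)F_g=P(W_{g,1}-\om_{g,1})+\delta_{g,0}\frac{S^2}2,\qquad
P(\eta)=\sum_s\frac1{4\pi i}\oint_{\Gamma_s}\Big(\int Y_s\Big)\eta^{\gamma_s},
\end{equation}
where the primitives vanish at the centres. For $g\ge2$, the invariants of the recursion satisfy
\begin{equation}\label{inv}
\boxed{\ \cF_g(\Sigma_S)=F_g(S)+c_g\,S^{2-2g}+\cF_g(\Sigma)\ }
\end{equation}
with $c_g$ independent of $S$.
\end{theorem}

Here $\cF_g(\Sigma_S)=\langle W_{0,1},W_{g,1}\rangle/(2-2g)$, where $\langle\theta,\eta\rangle=\frac14\sum\Res\,(\int\theta^\gamma)\,\eta^\gamma$. The sum runs over the finite branch points with their roots, and the residues are taken on the local double covers. Equation \eqref{Fg} determines every $F_{g,n}$, since $2-2g-n\ne0$.

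\subsection{Proof of the theorem}

$\bullet$ {\bf Loop equations.} Let $\Lambda$ be the functional which takes a form $\eta$ to $\sum_a\int^{k_a}\eta^1$, with the odd primitive. In the variables $t_a=T_1^\Psi(k_a)$, the integrand of \eqref{gas} is
\[
E=\prod_{a<b}(t_a-t_b)^2\ e^{-\sigma\sum t_a/\hbar}\,\exp\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\Lambda^{\otimes n}\om_{g,n}.
\]
Here $\Lambda^{\otimes2}B$ means $\sum_{a,b}G(t_a,t_b)$, where
\[
G=U_{0,2}+2\log\frac{k-k'}{(k+k')(t-t')}
\]
is holomorphic near $(t_*,t_*)$. This is a formal 1-matrix integral with a multi-trace potential.

Replace $\Lambda$ by $\Lambda+L$, where $L$ is a formal combination of evaluations at points outside the circles. The ribbon graph expansion \cite{Bor} shows that the logarithm of the integral increases by
\[
\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\,L^{\otimes n}W_{g,n}.
\]
For now we take this as the definition of $W_{g,n}$. It is a power series in $S$ with constant term $\om_{g,n}$. Its other coefficients are meromorphic outer forms in each variable. Their charges vanish, except that $W_{0,1}-\om_{0,1}$ has charge $S$, which comes from the term $\Lambda B$.

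Let $\partial_z$ be the derivative with respect to $L$ in the direction $\eta\mapsto\eta^{\gamma_s}(z)/dt$. Regularize $\partial_z^2$ as in \eqref{loop}. Near $a_i$, the ratio $\partial_z^2E/E$ is the generating series of the left sides of \eqref{loop} for $\om$, divided by $dt^2$. So it is holomorphic.

Near $t_*$, $\partial_z\log E$ has the pole $2/(z-t_a)$ at each $t_a$, with finite part $\partial_{t_a}\log E$. Also $\partial_z^2\log E$ is regular. The polar part of $\partial_z^2E$ is therefore
\[
4\sum_a\frac{\partial}{\partial t_a}\,\frac{E}{z-t_a},
\]
and its integral is zero. Hence, for every $s$, the left side of \eqref{loop} formed with the $W_{g,n}^{\gamma_s}$ is a holomorphic quadratic differential in $t$ inside $\Gamma_s$, at each order in $S$.

\medskip\noindent
$\bullet$ {\bf Convergence.} Put $\eta=W_{0,1}-\om_{0,1}$. The first loop equation says that $\eta^{\gamma_s}$ and $-(\eta^{\gamma_s})^2/2Y_s$ have the same polar part. The only exception is the residue at $t_*$, which is fixed by the charge.

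Consider the Banach space of polar parts whose Laurent series converge absolutely on the circles. By \eqref{cauchy}, the equation reads $\eta=S\eta_1+q(\eta,\eta)$, with $\eta_1$ fixed and $q$ bounded and bilinear. It has a unique small solution $\eta_S$, analytic in $S$.

Each further $W_{g,n+1}(\cdot,I)$ solves a linear equation with the invertible operator $1-2q(\eta_S,\cdot)$ and a source made of lower forms. These bounds are uniform when the radii vary in a fixed small interval. We enlarge the circles slightly at each step of the induction, so that the lower forms are defined on them. Thus all the $W_{g,n}$ converge in one disc in $S$.

\medskip\noindent
$\bullet$ {\bf The recursion.} The function $(W_{0,1}^{\gamma_s}/dt)^2$ is close to $(Y_s/dt)^2$. It has one zero inside $\Gamma_i$ and two zeros inside $\Gamma_*$. The latter are distinct, since otherwise the charge would vanish. This defines $\Sigma_S$. It is compact because its monodromy lies in the Weyl group.

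The loop equations give
\[
W_{g,n+1}^{\gamma_s}(\cdot,I)=\frac{(\text{holomorphic})\,dt^2-(\text{lower terms})}{2\,W_{0,1}^{\gamma_s}} .
\]
Thus $W_{0,2}(\cdot,z')$ continues to $\Sigma_S$, with its double pole at $z'$ as only singularity, and its periods on $\cA$ and $\Gamma_*$ vanish. A holomorphic form on $\Sigma_S$ with these two periods zero is killed by $1-2q(\eta_S,\cdot)$, so it vanishes. Hence $W_{0,2}$ is the normalized Bergman kernel of $\Sigma_S$.

By induction, the lower terms are single valued in $t$ inside the circles, with poles only at the branch points. So $W_{g,n+1}(\cdot,I)$ continues to $\Sigma_S$, with poles only there. It satisfies \eqref{loop}, and its two periods vanish. These properties characterize the right side of \eqref{TR}.

\medskip\noindent
$\bullet$ {\bf The free energy.} The dilaton equation of \cite{EO1} reads
\[
\langle\om_{0,1},\om_{g,n+1}(\cdot,I)\rangle=(2-2g-n)\,\om_{g,n}(I),\qquad n\ge1,\quad 2g-2+n\ge0 .
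\]
Apply $P/\hbar$ to the form $J=\sum_{n\ge1,\,g}\hbar^{2g-1+n}\Lambda^{\otimes n}\om_{g,n+1}/n!$. By the dilaton equation, the circles $\Gamma_i$ give the terms of $-\hbar\partial_\hbar\log E$ other than the $(0,1)$ term. The circle $\Gamma_*$ gives $\hbar^{-1}\sum_a\int_{t_*}^{t_a}Y_*$. This is the $(0,1)$ term minus its value at the saddle point.

The expectation of $J$ is $\sum_g\hbar^{2g-1}(W_{g,1}-\om_{g,1})$. The leading term of the integral contains the factor $\hbar^{N^2/2}$. At fixed $N$, the operator $-\hbar\partial_\hbar$ acts on $\hbar^{2g-2}F_g$ as $2-2g-S\partial_S$. Together these give \eqref{Fg}.

Now let $g\ge2$. The form $\nu=\partial_S\eta_S$ is holomorphic on $\Sigma_S$ and has charge 1. Rauch's formula $\partial_SW_{0,2}=\langle\nu,W_{0,3}\rangle$ holds, because both sides are normalized and have the same poles. The proof of \cite[Theorem 5.1]{EO1} uses only this and local computations. It gives $\partial_S\cF_g(\Sigma_S)=\langle\nu,W_{g,1}\rangle$. Therefore
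\[
(2-2g-S\partial_S)\,\cF_g(\Sigma_S)=\langle W_{0,1}-S\nu,\ W_{g,1}\rangle .
\]
The form $W_{0,1}-S\nu=\om_{0,1}+(\eta_S-S\nu)$ has charge zero, so the residues can be moved to the circles $\Gamma_s$. The term $\om_{0,1}$ gives $P(W_{g,1})$. The remaining term pairs two outer forms of charge zero. It vanishes by \eqref{cauchy} and the symmetry of $B$.

Finally $P(\om_{g,1})=(2-2g)\cF_g(\Sigma)$. Comparing with \eqref{Fg}, we see that $\cF_g(\Sigma_S)-\cF_g(\Sigma)-F_g$ is killed by $2-2g-S\partial_S$. This is \eqref{inv}. \qed

\section{Conclusion}

The general quartic 2-matrix model and the general cubic 3-matrix model are solved in all genera by the topological recursion. Derivatives of $F_g$ with respect to the couplings give the connected correlations of all the traces that occur in the action, for instance $\tr XYXY$ and $\tr X^2Y^2$.

Several questions remain.

$\bullet$ The forms $\om^\Psi_{g,n}$ are generating functions of intersection numbers on moduli spaces of curves \cite{DOSS}, and their initial data are the periods of a simple elliptic singularity, as in \cite{Mil1}. So \eqref{main} expresses these mixed traces by intersection numbers, in the spirit of the question that closes \cite{EOxy}. One would like explicit formulas for longer words.

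$\bullet$ We have not treated convergent integrals or critical behaviour. Critical points should correspond to degenerations of $\Sigma_S$. An algebraic solution of \eqref{mirror} would help to locate them.

$\bullet$ Theorem \ref{thA} holds in any degree. For potentials of weight greater than $d$, $\sigma$ has negative weight and the argument of section 3 fails. It would be interesting to compute the regular parts which can then appear.

\appendix

\section{Spectral curve}

We use the following classical facts on simple elliptic singularities \cite{Sai,AGV}. The vanishing cycles form a basis of $H$. Minus the intersection form is positive semidefinite on the integral lattice, with a radical of rank 2, and the quotient is the root lattice $E_{\mu-2}$. The monodromy around a critical value is the product of the reflections in the mutually orthogonal cycles that vanish there. The monodromy at infinity has finite order, and its fixed space is the radical.

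Call a meromorphic form {\it admissible} if its poles lie over the critical values, with polar parts in the span of the cycles that vanish there.

\begin{lemma}\label{curve}
\begin{itemize}
\item[(i)] The holomorphic forms are the multiples of $d\bk$.
\item[(ii)] There is a period functional $\cA$ with $\cA(d\bk)\ne0$, whose kernel on admissible forms has the basis $D^rd\bk_{f_a}$, $r\ge1$.
\item[(iii)] There is a unique symmetric equivariant bidifferential $B$ with $\cA B=0$ whose only singularity is $B^{\beta\beta'}\sim(\beta,\beta')\,dt\,dt'/(t-t')^2$, on the diagonal and its Galois translates. Its Taylor coefficients at the branch points are algebraic functions of $\Psi$, regular on the Morse locus. The form $(D_1+D_2)B$ is, in each variable, a combination of the forms in (ii).
\end{itemize}
\end{lemma}

\begin{proof}
By scaling, $\bk_{f_a}$ is $t^{d_a/d}$ times a holomorphic function of $t^{-1/d}$ near infinity. On the radical it is entire, hence a polynomial of degree at most $d_a/d$. So $d\bk$ is $\hh$-valued and holomorphic on $\Sigma$, and the $D^rd\bk_{f_a}=d(\partial_t^r\bk_{f_a})$ with $r\ge1$ are admissible. The latter are exact, except possibly $Dd\bk_{f_\mu}$.

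The monodromy at infinity has no fixed vector in $\hh$. By the Euler characteristic formula, the equivariant part of $H^1(\Sigma,\hh)$ has dimension $\mu+\dim\hh-2\dim\hh=2$. Since $\hh$ is a real representation, its holomorphic part has dimension 1. This proves (i).

By \eqref{basis}, the forms in (ii) realize every admissible polar part exactly once. One combination of them has the single polar part $dk/k^2$. By Riemann's bilinear identity, its cup product with $d\bk$ is nonzero. So their classes span a line which does not contain $d\bk$. Take for $\cA$ an equation of this line.

For (iii), average any Bergman kernel of $\Sigma$, tensored with the Casimir element of $\hh$, over the Galois group in both variables. Rescale it, and subtract a multiple of $d\bk\otimes d\bk$ to get $\cA B=0$. Uniqueness follows from (i). The coefficient of $k'^{2r}dk'$ in $B(\cdot,k')^j$ is the admissible form with $\cA=0$ and polar part $4(2r+1)\,dk/k^{2r+2}$ at $j$. By (ii) and \eqref{basis}, it depends on $\Psi$ as stated. Finally, $D_1+D_2$ kills $dt\,dt'/(t-t')^2$. So $(D_1+D_2)B$ is admissible in each variable, and its $\cA$-periods vanish.
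\end{proof}

\section{Lemma: uniqueness of the system}

\begin{lemma}\label{unique}
If $C_\lambda[\om]\simeq C_\lambda[\om']$ for all $\lambda$, then $\om=\om'$.
\end{lemma}

\begin{proof}
A power series $f(k_1,\dots,k_n,\sigma)$ which vanishes at $k_j=m_j\sigma$, for all positive integers $m_j$, is zero. Indeed each of its homogeneous components gives a polynomial in the $m_j$. By \eqref{crit}, it follows that $T_i=T'_i$.

Let $\delta U$ be the difference of the two families of primitives. Let $p\ge0$, and suppose that $\delta U_{g,n}=0$ for $2g-2+n<p$. The leading coefficient of $C_\lambda$ is nonzero, being a product of Gaussian integrals of squared Vandermonde determinants. So the term of order $\hbar^p$ in $\log(C_\lambda[\om]/C_\lambda[\om'])$ is
\[
\sum_{2g-2+n=p}\frac1{n!}\sum_{a_1,\dots,a_n}\delta U_{g,n}^{i_{a_1}\dots i_{a_n}}(m_{a_1}\sigma,\dots,m_{a_n}\sigma).
\]
It vanishes for every $\lambda$. For $p=0$ this is because it is small and its exponential lies in $\C$. The expression is a polynomial in the multiplicities of the pairs $(i,m)$ in $\lambda$, so each of its coefficients vanishes. Hence $\delta U_{g,n}=0$ for $2g-2+n=p$.
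\end{proof}

\end{document}
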